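\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.025in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}

\title{Operator bounds and the minimal spanning forest\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newman and Stein conjectured in 1994 that the minimal spanning forest of $\Z^d$ has infinitely many trees when $d$ is large. We prove this for the nearest-neighbour lattice with $d\geq 11$ and for sufficiently spread-out lattices with $d>6$. On the same lattices we show that: i) Two vertices at distance $R$ belong to the same tree with probability at most $R^{6-d+o(1)}$; ii) The trees are six-dimensional, as predicted by Jackson and Read; iii) The invasion percolation cluster is four-dimensional; iv) The largest label invaded after time $n$ is $p_c+n^{-1/2+o(1)}$. The proof adapts Hutchcroft's operator approach to nonamenable percolation. Disconnectedness and iv) hold on every transitive graph of polynomial growth whose critical two-point function belongs to $\ell^r$ for some $r<3/2$.
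\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite graph whose edges carry independent labels $U_e$, each uniform on $[0,1]$. The (wired) \textbf{minimal spanning forest} $\F$ is what remains when we erase every edge having the largest label on some cycle or on some doubly infinite simple path. On $\Z^d$ it is the limit of the minimal spanning trees of growing boxes. Connectivity need not survive this limit, and the most basic problem about $\F$ is to count its trees. We write $\F_x$ for the vertex set of the tree containing $x$.

The forest can also be grown locally. In \textbf{invasion percolation} we start from $\{x\}$ and repeatedly add the edge of least label leaving the current set, together with its new endpoint. The set $I(x)$ of vertices eventually reached is the \textbf{invasion basin} of $x$. It is known \cite{NS96}, \cite[Section 3]{LPS} that
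\begin{equation}\label{eq:basins}
I(x)\subseteq \F_x,\qquad\text{and}\qquad y\in\F_x \iff I(x)\cap I(y)\neq\emptyset .
\end{equation}
Newman and Stein \cite{NS94,NS96} introduced a highly disordered spin glass whose ground states correspond to choices of one sign for each tree of $\F$. This led them to the following conjecture.

\begin{conjecture}\label{conj}
If $d$ is sufficiently large, then the minimal spanning forest of $\Z^d$ has infinitely many trees almost surely.
\end{conjecture}

They placed the transition at $d=8$, reasoning that invasion basins should be four-dimensional. Jackson and Read \cite{JR} later argued, nonrigorously, that the trees are six-dimensional and that the transition is at $d=6$. Rigorously, the forest is known to be connected on $\Z^2$ \cite{CCN,AM} and on two-dimensional slabs \cite{NTW}. Its general theory is developed in \cite{Alex,LPS}, and invasion on regular trees is understood in detail \cite{AGHS}. Much has recently been learned about critical and slightly supercritical percolation in high dimensions; see for example \cite{BH,GHL}. However, we are not aware of a previous determination of the number of trees on $\Z^d$ for any $d\geq 3$.

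By a \textbf{high-dimensional lattice} we mean either the nearest-neighbour graph on $\Z^d$ with $d\geq 11$, or the spread-out graph on $\Z^d$ with $d>6$, in which distinct points are adjacent when their $\ell^\infty$ distance is at most a sufficiently large constant. Let $\Lambda_R$ be the graph-distance ball of radius $R$ about a fixed origin $o$.

\begin{thm}\label{thm:main}
On every high-dimensional lattice, the minimal spanning forest has infinitely many trees almost surely. Moreover, as $\dist(x,y)$ and $R$ tend to infinity,
\begin{align}
\P(y\in\F_x)&\leq \dist(x,y)^{6-d+o(1)},\label{eq:main1}\\
\E|\F_o\cap\Lambda_R|&=R^{6+o(1)},\quad\text{and}\label{eq:main2}\\
|I(o)\cap\Lambda_R|&=R^{4+o(1)}\quad\text{almost surely.}\label{eq:main3}
\end{align}
\end{thm}

This proves Conjecture \ref{conj}, and the spread-out case shows that disconnectedness occurs below eight dimensions. We prove nothing for $3\leq d\leq 6$. For the nearest-neighbour lattice with $7\leq d\leq 10$, we obtain disconnectedness only conditionally on the estimate \eqref{eq:twopoint} below.

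Our method comes from Hutchcroft's paper on the $L^2$ boundedness condition \cite{H20}. Call an edge \textbf{$p$-open} if its label is at most $p$. Let $p_c$ be the critical probability, and let $T(x,y)$ be the probability that $x$ and $y$ are joined by a $p_c$-open path. The idea of \cite{H20} is to regard $T$ as an operator. Decompositions of open paths become entrywise inequalities between products of matrices, and norm bounds and interpolation then turn these into geometric information. The hypothesis used there, that $T$ is bounded on $\ell^2(V)$, has since been proved for all nonamenable quasi-transitive graphs \cite{OAI}. It is false on $\Z^d$. We replace it by boundedness from $\ell^1$ to $\ell^r$, and say that a transitive graph satisfies the \textbf{$\ell^r$ condition} if
\begin{equation}\label{eq:lr}
\sum_{x\in V}T(o,x)^r<\infty\qquad\text{for some }1<r<3/2.
\end{equation}
Write $\langle x\rangle=\max\{1,\dist(o,x)\}$. On high-dimensional lattices the lace expansion \cite{HHS,Hara,FH} gives
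\begin{equation}\label{eq:twopoint}
T(x,y)\asymp\langle x-y\rangle^{2-d},
\end{equation}
and this estimate implies \eqref{eq:lr} exactly when $d>6$.

Let $Z_n$ be the supremum of the labels of the edges that the invasion from $o$ adds once it has at least $n$ vertices. The convergence of $Z_n$ to $p_c$ goes back to Chayes, Chayes and Newman \cite{CCN}. Determining its rate is the main step in our argument.

\begin{thm}\label{thm:general}
Let $G$ be an infinite, connected, transitive graph of polynomial growth that satisfies the $\ell^r$ condition. Then the following hold.
\begin{enumerate}
\item $Z_n-p_c=n^{-1/2+o(1)}$ almost surely.
\item $\P(y\in\F_x)\to0$ as $\dist(x,y)\to\infty$, and $\F$ has infinitely many trees almost surely.
\end{enumerate}
\end{thm}

An invasion basin consists of critical clusters joined by edges whose labels slightly exceed $p_c$. The sum over all such chains of clusters diverges, as it must for a supercritical two-point function. We avoid this sum by expanding only the last few links of a chain. The rest of the invasion is treated as an arbitrary set of known cardinality, and an operator bound applies to any such set. After collecting the critical estimates in Section \ref{sec:critical}, we proceed as follows.
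\begin{enumerate}
\item Section \ref{sec:capacity}: If the invaded set has large capacity, then the next label is close to $p_c$. This rests on a version for sets of the sphere lower bound of \cite[Proposition 3.6]{H20}.
\item Section \ref{sec:exponent}: If the past labels were close to $p_c$, then the invaded set has large capacity. Alternating these two implications drives the exponent up to $1/2$.
\item Section \ref{sec:merge}: Two invasions with this exponent are unlikely to meet.
\item Section \ref{sec:dimension}: On $\Z^d$, the same estimates identify the dimensions.
\end{enumerate}
We use the Harris and BK inequalities without further reference.

\section{Critical estimates under the $\ell^r$ condition}\label{sec:critical}

From now on $G$ satisfies the hypotheses of Theorem \ref{thm:general}, so that in particular $0<p_c<1$. The letters $c,C$ denote positive constants that may depend on $G$ and on exponents that have been fixed. Unless stated otherwise, \emph{open} means $p_c$-open. We write $K_v$ for the open cluster of $v$ and $K_v^W$ for its open cluster in $G\setminus W$. We set $f(D)=\sum_{x\in D}f(x)$, and let $\partial W$ be the set of oriented edges $(u,v)$ with $u\in W$ and $v\notin W$.

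Put $\kappa=1-1/r$. By increasing $r$ we may assume that $1/4<\kappa<1/3$. Since $T$ is symmetric, \eqref{eq:lr} says that $\|T\|_{1\to r}=\|T\|_{1/\kappa\to\infty}<\infty$. By the Riesz--Thorin theorem, $\|T\|_{\alpha\to\beta}<\infty$ whenever $\alpha,\beta\in[1,\infty]$ and $1/\alpha-1/\beta\geq\kappa$. In particular, for every finite $D\subseteq V$,
\begin{equation}\label{eq:norms}
\|T\|_{3/2\to3}<\infty\qquad\text{and}\qquad \|T^3\one_D\|_\infty\leq C|D|^{3\kappa}.
\end{equation}
Also $T^3(o,\cdot)\in\ell^{1/(1-3\kappa)}$, so that $T^3(x,y)\to0$ as $\dist(x,y)\to\infty$. The Harris inequality gives
\begin{equation}\label{eq:harris}
T(v,z)\leq p_c^{-1}T(u,z)\qquad\text{whenever $u$ and $v$ are adjacent.}
\end{equation}
By \eqref{eq:norms} the triangle condition $T^3(o,o)<\infty$ holds. Consequently \cite{AN,BA,H22}, the susceptibility $\chi_q$, the critical volume tail and the percolation probability $\theta$ satisfy
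\begin{equation}\label{eq:mf}
\chi_q\asymp(p_c-q)^{-1},\qquad \P(|K_o|\geq m)\leq Cm^{-1/2},\qquad \theta(p_c+\eps)\leq C\eps
\end{equation}
for $q<p_c$ and $m,\eps>0$. In particular all open clusters are finite.

We borrow a notation from random matrix theory. For nonnegative random variables $Y,Y'$ depending on $n$ and possibly on other parameters, we write $Y\prec Y'$ if for all $\delta,k>0$ we have $\P(Y>n^\delta Y')\leq n^{-k}$ for all large $n$, uniformly in the other parameters. This relation is transitive and absorbs powers of $\log n$. It is preserved by sums and maxima over polynomially many terms, such as over the vertices of $\Lambda_n$. A probability is \textbf{negligible} if it is $O(n^{-k})$ for every $k$.

\begin{lemma}\label{lem:moment}
Uniformly in $v\in V$ and $f:V\to[0,\infty)$, we have $f(K_v)\prec\|f\|_{3/2}$.
\end{lemma}

\begin{proof}
The tree-graph inequality \cite{AN} bounds the function $v\mapsto\E[f(K_v)^k]$ by a sum of $(2k-3)!!$ functions. Each is obtained from $k$ copies of $Tf$ by $k-1$ applications of the operation $(g,g')\mapsto T(gg')$. Since $\|T(gg')\|_3\leq\|T\|_{3/2\to3}\|g\|_3\|g'\|_3$, each has $\ell^3$ norm, and hence supremum, at most $\|T\|_{3/2\to3}^{2k-1}\|f\|_{3/2}^k$. Now apply Markov's inequality with $k$ large.
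\end{proof}

Let $B_R=B_R^W(v)$ and $S_R=S_R^W(v)$ be the ball and sphere of radius $R$ about $v$ in the intrinsic metric of $K_v^W$. These have the following \textbf{regeneration property}. Given the states of the edges touching $B_{\ell-1}$, which determine $S_\ell$, the configuration on $G\setminus(W\cup B_{\ell-1})$ is an independent percolation. In this configuration, every vertex of $S_{\ell+\ell'}$ is at intrinsic distance exactly $\ell'$ from some vertex of $S_\ell$.

The next lemma is standard. Its proof combines arguments of Sapozhnikov \cite{Sap}, Kozma and Nachmias \cite{KN09}, and Nachmias and Peres \cite{NP}. We include it because uniformity in $W$ is important to us.

\begin{lemma}\label{lem:intrinsic}
For every finite $W\subseteq V$, every $v\notin W$ and all $R,m\geq1$,
\begin{equation}\label{eq:intrinsic}
\E\exp\bigl(c|B_R|/R^2\bigr)\leq2\qquad\text{and}\qquad \P\bigl(S_R\neq\emptyset,\ |B_R|\leq m\bigr)\leq Ce^{-cR^2/m}.
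\end{equation}
\end{lemma}

\begin{proof}
For the first bound we may take $W=\emptyset$. Let $q=p_c(1-1/(2R))$. Given the open edges, an open path of length at most $R$ is $q$-open with probability at least $1/2$. Hence
\begin{equation}\label{eq:sap}
\P(z\in B_R(v))\leq2\,\P(v\text{ and }z\text{ are joined by a $q$-open path}),
\end{equation}
and $\E|B_R|\leq2\chi_q\leq CR$. Apply the tree-graph argument to a geodesic tree rooted at $v$, all of whose segments have length at most $R$. This gives $\E|B_R|^k\leq(2k-3)!!\,(CR)^{2k-1}$, and the first bound follows.

Let $\Gamma(R)=\sup_{W,v}\P(S_R\neq\emptyset)$ and let $\eta>0$. If $|K_v^W|\leq\eta R^2$, then some sphere with radius in $[R,2R]$ has at most $\eta R$ vertices. Regenerating at the first such sphere and using \eqref{eq:mf}, we get
\[
\Gamma(3R)\leq\eta R\,\Gamma(R)^2+C\eta^{-1/2}R^{-1}.
\]
Take $C_0$ large and $\eta=C_0^{-4/3}$. Induction gives $\Gamma(3^k)\leq C_03^{-k}$, so that $\Gamma(R)\leq C/R$ for all $R$.

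For the second bound we may assume that $m\geq R$. Call a radius \emph{thin} if its sphere is nonempty and has at most $2m/R$ vertices. Choose an integer $\ell\leq Cm/R$ with $(2m/R)\Gamma(\ell)\leq1/2$. Let $j_1$ be the first thin radius, and let $j_{i+1}$ be the first thin radius that is at least $j_i+\ell$. By regeneration, given that $j_i$ exists, $j_{i+1}$ exists with probability at most $1/2$. On the event in question at least $R/2$ radii are thin, so at least $R/(2\ell)\geq cR^2/m$ of the $j_i$ exist.
\end{proof}

\section{Invasion levels and capacity}\label{sec:capacity}

When the invasion enters an open cluster, it exhausts that cluster before using another label above $p_c$. We may therefore run it one cluster at a time. Set $W_{-1}=\emptyset$, $v_0=o$ and $W_0=K_0=K_o$. For $j\geq1$, let $e_j=(u_j,v_j)$ be the edge of least label in $\partial W_{j-1}$, and set
\[
K_j=K_{v_j},\qquad W_j=W_{j-1}\cup K_j,\qquad \lambda_j=U_{e_j}-p_c>0 .
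\]
We call $e_j$ the \textbf{entry edge} of $K_j$, $\lambda_j$ its \textbf{level}, and the cluster containing $u_j$ its \textbf{parent}. Thus $I(o)=\bigcup_jW_j$ and $Z_n-p_c=\sup\{\lambda_{j+1}:|W_j|\geq n\}$.

Each step reveals information in two stages. Suppose the labels of all edges touching $W_{j-1}$ are known; these determine $v_j$.
\begin{enumerate}
\item[(E1)] Reveal which edges touching $K_j$ are open. Conditionally on the past, $K_j$ is distributed as $K_{v_j}^{W_{j-1}}$ in an independent percolation.
\item[(E2)] Reveal the remaining labels of edges touching $K_j$. Conditionally on the past, including (E1), the edges from $K_j$ to $V\setminus W_j$ have independent labels, uniform on $(p_c,1]$.
\end{enumerate}

Define the \textbf{capacity} of a finite nonempty set $W$ by
\[
\capa(W)=\max_{\emptyset\neq D\subseteq W}\ \frac{|D|}{\max_{x\in W}T\one_D(x)},
\]
so that $1\leq\capa(W)\leq|W|$. The goal of this section is the following bound.

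\begin{prop}\label{prop:level}
We have $\max\bigl\{\lambda_{j+1}\capa(W_j)^{1/2}:j\geq0,\ |W_j|\leq n\bigr\}\prec1$.
\end{prop}

Here and below an empty maximum is zero. We begin by showing that a set of large capacity cannot block the growth of clusters from its own boundary. The argument extends that of \cite[Proposition 3.6]{H20}, which builds on \cite{DT}.

\begin{lemma}\label{lem:sphere}
For every finite nonempty $W$ and every $\ell\geq1$, we have $\sum_{(u,v)\in\partial W}\E|S_\ell^W(v)|\geq\capa(W)$.
\end{lemma}

\begin{proof}
Let $q<p_c$, and write $\E_q$ when clusters and spheres are formed from $q$-open edges. Fix $w\in W$. Split a simple path from $w$ to a vertex outside $W$ at its last visit to $W$. The BK inequality and regeneration give
\[
\chi_q\leq|W|+\sum_{(u,v)\in\partial W}T(w,u)\,\E_q|K_v^W|\leq|W|+\sum_{(u,v)\in\partial W}T(w,u)\Bigl(|\Lambda_\ell|+\chi_q\,\E_q|S_\ell^W(v)|\Bigr).
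\]
Divide by $\chi_q$ and let $q\uparrow p_c$. Since $\chi_q\to\infty$ and $\E_q|S^W_\ell(v)|$ is a polynomial in $q$, we obtain
\[
1\leq\sum_{(u,v)\in\partial W}T(w,u)\,\E|S_\ell^W(v)|.
\]
Summing over $w\in D$ and bounding $T\one_D(u)$ by its maximum over $W$ proves the claim.
\end{proof}

We next convert this into a bound on the probabilities of increasing events. Let
\[
\Phi_m(W)=\sum_{(u,v)\in\partial W}\P(|K_v^W|>m).
\]

\begin{lemma}\label{lem:escape}
For every finite nonempty $W$ and all $m,L\geq1$,
\[
\Phi_m(W)\geq\frac{\capa(W)}{2L^2\sqrt m}-C|W|e^{-cL}.
\]
\end{lemma}

\begin{proof}
Let $R=\lceil L\sqrt m\rceil$ and $N_v=|B_{2R}^W(v)\setminus B_R^W(v)|$. The two parts of \eqref{eq:intrinsic} give, in turn,
\[
\E N_v\leq LR^2\,\P\bigl(S_R^W(v)\neq\emptyset\bigr)+CR^2e^{-cL}\leq LR^2\Bigl(\P(|K_v^W|>m)+Ce^{-cL}\Bigr).
\]
On the other hand, $\sum_{(u,v)\in\partial W}\E N_v\geq R\capa(W)$ by Lemma \ref{lem:sphere}. Compare the two bounds and use $R\leq2L\sqrt m$.
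\end{proof}

Before the invasion uses a level above $\lambda$, it must have tried every boundary edge up to that level. Each trial had a chance of finding a large cluster.

\begin{lemma}\label{lem:test}
For all $\lambda,s>0$ and $m\geq1$,
\[
\P\Bigl(\text{for some $j\geq0$: }\ \lambda_{j+1}>\lambda,\ \ \max_{i\leq j}|K_i|\leq m,\ \text{ and }\ \Phi_m(W_j)\geq s\Bigr)\leq e^{-\lambda s}.
\]
\end{lemma}

\begin{proof}
We may assume that $p=p_c+\lambda<1$. Grow a union $Y$ of open clusters, starting from $Y=K_o$, by the following rules. When a cluster is added, we reveal only which edges touching it are open.
\begin{itemize}
\item If $\partial Y$ contains an untested edge, take the first such edge $(u,v)$ in a fixed enumeration and \emph{test} it, by revealing whether it is $p$-open. If it is, add $K_v$ to $Y$.
\item Otherwise \emph{jump}: reveal the labels on $\partial Y$, and add the cluster at the far end of the edge of least label.
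\end{itemize}
Let $j_1<j_2<\cdots$ be the indices $j$ with $\lambda_{j+1}>\lambda$, that is, those for which $\partial W_j$ has no $p$-open edge. Then $W_{j_1}$ is the $p$-open cluster of $o$, and $W_{j_{k+1}}$ is the union of the $p$-open clusters meeting $W_{j_k+1}$. By induction, whenever $j_k$ exists, the $k$th jump takes $Y$ from $W_{j_k}$ to $W_{j_k+1}$.

Given the past, an untested edge of $\partial Y$ has a uniform label on $(p_c,1]$, independently of the configuration on $G\setminus Y$. A test of $(u,v)$ therefore adds a cluster with more than $m$ vertices with conditional probability at least $\lambda\pi$. Here $\pi=\P(|K_v^Y|>m)$ is evaluated with $Y$ and $v$ held fixed. Since $(1-t)e^t\leq1$, the process
\[
\one(\text{no test has yet added more than $m$ vertices})\,\exp\Bigl(\lambda\sum_{\text{tests so far}}\pi\Bigr)
\]
is a nonnegative supermartingale started at $1$.

Suppose that $j$ is as in the statement. By the time of the jump from $W_j$, every $(u,v)\in\partial W_j$ has been tested at a moment when $Y\subseteq W_j$. That test had $\pi\geq\P(|K_v^{W}|>m)|_{W=W_j}$. The supermartingale has therefore reached $e^{\lambda s}$, and the maximal inequality completes the proof.
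\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Fix $\delta>0$ and let $L=n^\delta$. By Lemma \ref{lem:moment} with $f=T(x,\cdot)$, outside an event of negligible probability we have $T\one_{K_v}(x)\leq L$ for all $v,x\in\Lambda_n$. Assume that this holds. If $|W_j|\leq n$ then $W_j\subseteq\Lambda_n$, and taking $D=K_i$ in the definition of capacity gives
\[
|K_i|\leq L\capa(W_j)\qquad\text{for every }i\leq j.
\]
Let $k\leq n$ be a power of two and put $m=2kL$. If $|W_j|\leq n$ and $k\leq\capa(W_j)<2k$, then $\max_{i\leq j}|K_i|\leq m$. Moreover, Lemma \ref{lem:escape} gives $\Phi_m(W_j)\geq ck^{1/2}L^{-5/2}$ for large $n$. By Lemma \ref{lem:test}, the probability that some such $j$ has $\lambda_{j+1}>L^3k^{-1/2}$ is at most $\exp(-cL^{1/2})$. A union bound over $k$ completes the proof, since $\delta$ was arbitrary.
\end{proof}

\section{The invasion exponent}\label{sec:exponent}

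In this section we prove the first part of Theorem \ref{thm:general}. For $0\leq a\leq1/2$, consider the statement
\begin{equation}\label{eq:H}
\max\bigl\{\lambda_{j+1}|W_j|^{a}:j\geq0,\ |W_j|\leq n\bigr\}\prec1.\tag{$\mathrm H_a$}
\end{equation}

\begin{prop}\label{prop:half}
The statement $(\mathrm H_{1/2})$ holds. Consequently, for every $0<a<1/2$ and $k\geq1$,
\begin{equation}\label{eq:alltimes}
\P\bigl(\lambda_{j+1}>A|W_j|^{-a}\text{ for some }j\geq0\bigr)=O(A^{-k})\qquad\text{as }A\to\infty.
\end{equation}
\end{prop}

Enumerate $I(o)$ as $x_1=o,x_2,\ldots$ by listing $K_0,K_1,\ldots$ in turn. Within $K_j$, order the vertices by intrinsic distance from $v_j$, breaking ties by a fixed rule. The sets $X_s=\{x_1,\ldots,x_s\}$ are connected, and $X_{|W_j|}=W_j$. The following lemma expands the last link in the chain of clusters leading to an invaded vertex.

\begin{lemma}\label{lem:peel}
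Suppose that \eqref{eq:H} holds. Let $s\leq n$, and let $f,g:V\to[0,\infty)$ and $M>0$ be deterministic. Then
\begin{equation}\label{eq:peel1}
\sum_{j\geq1:\,|W_{j-1}|<s}g(u_j)\prec\|g\|_\infty+\sum_{i\leq s}i^{-a}g(x_i).
\end{equation}
If $\|Tf\|_\infty\leq CM$, and $f(K_v)\prec M$ uniformly in $v\in\Lambda_n$, then
\begin{equation}\label{eq:peel2}
f(X_s)\prec M+\sum_{i\leq s}i^{-a}Tf(x_i)\prec M+\max_{t\leq s}t^{-a}\,(Tf)(X_t).
\end{equation}
In particular, \eqref{eq:peel2} always holds with $M=\|f\|_{3/2}$.
\end{lemma}

\begin{proof}
Let $(Y_i)$ be an adapted sequence with values in $[0,H]$, where $H$ is deterministic. Since $e^t\leq1+2t$ on $[0,1]$, the process $\exp\bigl(H^{-1}\sum_{i\leq k}(Y_i-2\E[Y_i\mid\text{past}])\bigr)$ is a supermartingale. Hence
\begin{equation}\label{eq:chernoff}
\sum_iY_i\prec H+\sum_i\E[Y_i\mid\text{past}].
\end{equation}

Fix $\delta>0$. If $x_i\in K_l$, let $N_i$ be the number of edges from $x_i$ to $V\setminus W_l$ with label at most $p_c+n^\delta i^{-a}$. If $u_j=x_i$ then $i\leq|W_{j-1}|$. Thus, by \eqref{eq:H}, outside an event of negligible probability the left side of \eqref{eq:peel1} is at most $\sum_{i\leq s}N_ig(x_i)$. Carry out (E2) one vertex at a time, in the order of the enumeration. Then $x_i$ is known before $N_i$ is revealed, and the conditional mean of $N_i$ is at most $Cn^\delta i^{-a}$. As $N_i\leq C$ and $\delta$ is arbitrary, \eqref{eq:peel1} follows from \eqref{eq:chernoff}.

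Next, $f(X_s)\leq\sum_{j\geq0}f(K_j)\one(|W_{j-1}|<s)$. All the relevant $v_j$ lie in $\Lambda_n$, so truncating each term at $n^\delta M$ changes the sum only with negligible probability. By (E1), the conditional mean of $f(K_j)$ is at most $Tf(v_j)$. Using \eqref{eq:chernoff} and then \eqref{eq:harris}, we get
\[
f(X_s)\prec M+\sum_{j\geq0:\,|W_{j-1}|<s}Tf(v_j)\leq CM+C\sum_{j\geq1:\,|W_{j-1}|<s}Tf(u_j).
\]
Applying \eqref{eq:peel1} with $g=Tf$ gives the first bound in \eqref{eq:peel2}. The second follows by grouping the indices $i$ dyadically. The final assertion follows from \eqref{eq:norms} and Lemma \ref{lem:moment}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
The statement $(\mathrm H_0)$ is trivial. Suppose that \eqref{eq:H} holds, and let $x\in\Lambda_n$ and $s\leq n$. We apply Lemma \ref{lem:peel} twice.

The function $g=T^2(x,\cdot)$ has $\|g\|_3\leq C$. Its truncation $f=g\one(g>s^{-1/2})$ satisfies
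\[
\|f\|_{3/2}\leq\bigl(s^{3/4}\|g\|_3^3\bigr)^{2/3}\leq Cs^{1/2},\qquad g(X_s)\leq s^{1/2}+f(X_s),\qquad Tf\leq T^3(x,\cdot).
\]
By \eqref{eq:peel2}, \eqref{eq:norms} and the inequality $3\kappa>a$,
\[
T^2\one_{X_s}(x)\prec s^{1/2}+\max_{t\leq s}t^{-a}\,T^3\one_{X_t}(x)\prec s^{1/2}+s^{3\kappa-a}.
\]
Now apply \eqref{eq:peel2} to $f=T(x,\cdot)$, whose $\ell^{3/2}$ norm is a constant. This gives
\[
T\one_{X_s}(x)\prec1+\max_{t\leq s}t^{-a}\,T^2\one_{X_t}(x)\prec s^{b},\qquad\text{where }b=\max\{1/2-a,\ 3\kappa-2a\}\geq0.
\]
Take a union bound over $x$ and $s$, and choose $D=W_j$ in the definition of capacity. We find that $|W_j|^{1-b}\prec\capa(W_j)$ simultaneously for all $j$ with $|W_j|\leq n$. Proposition \ref{prop:level} now yields $(\mathrm H_{a'})$ with
\[
a'=\frac{1-b}2=\min\Bigl\{\frac14+\frac a2,\ a+\frac{1-3\kappa}2\Bigr\}.
\]
Since $\kappa<1/3$, the iterates of $a\mapsto a'$ started from $0$ increase to $1/2$. Thus \eqref{eq:H} holds for every $a<1/2$. This implies $(\mathrm H_{1/2})$, because $|W_j|^{1/2}\leq n^{1/2-a}|W_j|^a$ when $|W_j|\leq n$.

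Finally, $\lambda_{j+1}>A|W_j|^{-a}$ forces $|W_j|\geq A^2$. We obtain \eqref{eq:alltimes} by summing the failure probabilities in $(\mathrm H_{1/2})$, with $\delta=1/2-a$, over all dyadic $n\geq A^2$.
\end{proof}

We record two consequences. Let $J_n$ be the number of $j\geq0$ with $|W_{j-1}|<n$. Taking $g\equiv1$ and $a=1/2$ in \eqref{eq:peel1} gives
\begin{equation}\label{eq:count}
J_n\prec n^{1/2}.
\end{equation}
Next, suppose that $Z_n\leq p_c+\eps$. Let $j$ be the last index with $\lambda_j>\eps$, or $0$ if there is none. Then $|W_{j-1}|<n$, and no later entry edge starts in $W_{j-1}$. Hence
\begin{equation}\label{eq:pond}
I(o)\setminus W_{j-1}\text{ lies in a single infinite $(p_c+\eps)$-open cluster of }G\setminus W_{j-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:general}, part 1]
The upper bound follows from \eqref{eq:alltimes}. For the lower bound, let $\delta>0$ and $\eps=n^{-1/2-2\delta}$. For each fixed $j$, the probability that $v_j$ is in an infinite $(p_c+\eps)$-open cluster of $G\setminus W_{j-1}$ is at most $\theta(p_c+\eps)\leq C\eps$. By \eqref{eq:count} and \eqref{eq:pond},
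\[
\P(Z_n\leq p_c+\eps)\leq\P(J_n>n^{1/2+\delta})+C\eps n^{1/2+\delta}\leq Cn^{-\delta}.
\]
Apply the Borel--Cantelli lemma along powers of two and use the monotonicity of $Z_n$.
\end{proof}

\section{Disconnectedness of the forest}\label{sec:merge}

Newman and Stein proposed to separate two invasions by showing that they never touch. This cannot be expected below eight dimensions. We use instead that two basins can share a vertex only by sharing an entire open cluster, and we trace the ancestry of that cluster back $k$ generations in each invasion.

For each $z\in V$, fix a family $\mathcal J_z$ of finite sets and a function $\eps_z:\{1,2,\ldots\}\times V\to[0,\infty)$ that is nonincreasing in its first argument. Applying the notation of the previous sections to the invasion from $z$, we call this invasion \textbf{tame} if
\[
\lambda_j\leq\eps_z(|W_{j-1}|,u_j)\ \text{ for all }j\geq1\qquad\text{and}\qquad X_i\in\mathcal J_z\ \text{ for all }i\geq1.
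\]
Let $D_i$ be the operator of multiplication by $\eps_z(i,\cdot)$. For fixed $k\geq1$, define the random function
\[
F_z=\sum_{i:\,X_i\in\mathcal J_z}(D_iT)^{k-1}D_i\one_{x_i}+\sum_{l=0}^{k-1}(D_1T)^l\one_z .
\]

\begin{lemma}\label{lem:merge}
There is a constant $C_k$, depending only on $G$ and $k$, such that for all $x,y\in V$,
\[
\P\bigl(y\in\F_x\text{ and the invasions from $x$ and $y$ are tame}\bigr)\leq C_k\,\E\langle F_x,TF_y\rangle .
\]
\end{lemma}

\begin{proof}
Use unprimed notation for the invasion from $x$ and primed notation for the invasion from $y$. On the event in question, \eqref{eq:basins} gives $j,j'$ with $K_j=K'_{j'}$. Choose them with $j+j'$ minimal, so that
\begin{equation}\label{eq:firstmeet}
W_j\cap W'_{j'}=K_j.
\end{equation}

Suppose first that this cluster has at least $k$ ancestors in each invasion. Let $K_g$ be its $k$th ancestor in the first. Let $x_i\in K_g$ be the initial vertex of the entry edge by which the line of descent leaves $K_g$, and define $g',i'$ similarly. Following the two lines of descent gives a simple path from $x_i$ to $x'_{i'}$. It consists of $2k$ entry edges separated by $2k-1$ open paths, possibly of length zero. By \eqref{eq:firstmeet}, the sets $W_g$ and $W'_{g'}$ are disjoint, and the interior vertices of the path avoid both. By tameness and the monotonicity of $\eps_x$, each of the $k$ entry edges $(u,v)$ on the side of $x$ has label in $(p_c,p_c+\eps_x(i,u)]$. The corresponding statement holds on the side of $y$.

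Now fix $i$ and $i'$. Run the first invasion up to the end of stage (E1) for the cluster $K_g$ containing $x_i$. Do the same for the second invasion and the cluster $K'_{g'}$ containing $x'_{i'}$. This reveals only the labels of the edges touching $W_{g-1}\cup W'_{g'-1}$, and which edges touching $K_g\cup K'_{g'}$ are open. It determines $X_i$ and $X'_{i'}$.

Condition on this information, and suppose that $W_g\cap W'_{g'}=\emptyset$. The edges not touching $W_g\cup W'_{g'}$ have uniform labels on $[0,1]$. The edges from $K_g\cup K'_{g'}$ to the complement of $W_g\cup W'_{g'}$ have uniform labels on $(p_c,1]$. All these labels are independent. Sum over the positions of the $2k$ entry edges, and apply the BK inequality to the open paths between them. Then use \eqref{eq:harris} to replace the terminal vertex of each entry edge by its initial vertex. The conditional probability that a path of the above kind exists is thus at most
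\[
C_k\bigl\langle(D_iT)^{k-1}D_i\one_{x_i},\ T\,(D'_{i'}T)^{k-1}D'_{i'}\one_{x'_{i'}}\bigr\rangle .
\]
Multiply by $\one(X_i\in\mathcal J_x,\ X'_{i'}\in\mathcal J_y)$, take expectations, and sum over $i$ and $i'$. This gives the contribution of the first sums in $F_x$ and $F_y$.

If $K_j$ has exactly $l<k$ ancestors in the invasion from $x$, we start the path at $x$ itself and reveal nothing about that invasion. Before reaching $K_j$, the path then consists of $l$ open paths, each followed by an entry edge $(u,v)$ with label in $(p_c,p_c+\eps_x(1,u)]$. By \eqref{eq:firstmeet}, this part of the path avoids any set $W'_{g'}$ revealed on the other side. The same estimate therefore holds with $(D_1T)^l\one_x$ in the first slot. Treating the side of $y$ in the same way and adding up the cases proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, part 2]
Choose $a<1/2$ with $\eta=4a-1-3\kappa>0$, and let $A\geq1$. Apply Lemma \ref{lem:merge} with $k=2$ and $\eps_z(i,u)=Ai^{-a}$, taking $\mathcal J_z$ to be the family of all finite sets. Since $x_1=x$ and the diagonal entries of $T$ equal $1$, we have $F_x\leq3A^2\sum_ii^{-2a}T\one_{x_i}$, and similarly for $y$. Together with \eqref{eq:alltimes}, this gives
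\begin{equation}\label{eq:doublesum}
\P(y\in\F_x)\leq\frac CA+CA^4\,\E\sum_{i,i'\geq1}(ii')^{-2a}\,T^3(x_i,x'_{i'}).
\end{equation}
Consider a dyadic block $s\leq i<2s$, $s'\leq i'<2s'$, and suppose by symmetry that $s\geq s'$. Summing first over $i$ and using \eqref{eq:norms}, we see that the block contributes at most
\[
C(ss')^{-2a}s's^{3\kappa}\leq Cs^{-\eta}
\]
to the double sum, whatever the positions of the vertices. For dyadic $N\geq2$, the terms with $\max\{i,i'\}\geq N$ therefore contribute at most $CN^{-\eta}\log N$. There are finitely many other terms, and each has $\dist(x_i,x'_{i'})\geq\dist(x,y)-2N$, so they tend to zero uniformly as $\dist(x,y)\to\infty$. Letting $\dist(x,y)$, then $N$, and then $A$ tend to infinity in \eqref{eq:doublesum} shows that $\P(y\in\F_x)\to0$.

For each $m$, a union bound now shows that $m$ sufficiently distant vertices lie in distinct trees with probability arbitrarily close to $1$. Hence $\F$ has at least $m$ trees almost surely, for every $m$.
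\end{proof}

\section{Dimensions of basins and trees}\label{sec:dimension}

We now take $G$ to be a high-dimensional lattice and complete the proof of Theorem \ref{thm:main}. Besides \eqref{eq:twopoint}, we use two known estimates. The first is due to Hutchcroft, Michta and Slade \cite[Theorem 1.1]{HMS}: for $q<p_c$,
\begin{equation}\label{eq:hms}
\P(o\text{ and }z\text{ are joined by a $q$-open path})\leq C\exp\bigl(-c(p_c-q)^{1/2}\langle z\rangle\bigr).
\end{equation}
The second is due to Aizenman \cite{Aiz}; see also \cite[Section 4]{KN11}. For $R,t\geq1$,
\begin{equation}\label{eq:aiz}
\P\Bigl(\max_v|K_v\cap\Lambda_R|\geq tR^4\Bigr)\leq CR^de^{-ct}.
\end{equation}

\begin{prop}\label{prop:four}
For every $\delta>0$ and $k\geq1$, with probability $1-O(A^{-k})$ as $A\to\infty$ we have
\[
\langle x_i\rangle\leq Ai^{1/4+\delta}\ \text{ for all }i\geq1\qquad\text{and}\qquad|I(o)\cap\Lambda_R|\leq AR^{4+\delta}\ \text{ for all }R\geq1.
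\]
\end{prop}

\begin{proof}
\emph{The extent of one cluster.} Order $K_v$ by intrinsic distance from $v$, and let $\rho_s(v)$ be the greatest graph distance from $v$ to one of its first $s$ vertices. Let $L$ be an arbitrarily small power of $n$, and let $R=\lceil L\sqrt s\rceil$. By \eqref{eq:intrinsic}, these vertices lie in $B_R(v)$ except with negligible probability. By \eqref{eq:sap} and \eqref{eq:hms}, $B_R(v)$ lies within distance $L\sqrt R$ of $v$ except with negligible probability. Hence
\begin{equation}\label{eq:extent}
\rho_s(v)\prec s^{1/4}\qquad\text{uniformly in $v$ and }s\leq n.
\end{equation}

\emph{The number of ancestors.} By $(\mathrm H_{1/2})$ we may assume that $\lambda_j\leq L|W_{j-1}|^{-1/2}$ whenever $j\geq1$ and $|W_{j-1}|<n$. Fix a dyadic $t\leq n$ and put $\eps=Lt^{-1/2}$. Suppose that some line of descent contains $m+1$ clusters $K_j$ with $t\leq|W_{j-1}|<\min\{2t,n\}$. These form a chain of distinct open clusters, the first of which meets $\Lambda_n$. Consecutive clusters are joined by edges with labels in $(p_c,p_c+\eps]$, and the first $m$ have total size at most $2t$.

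We count such chains from a fixed starting vertex by revealing their clusters in order, each in the complement of the preceding ones. For $h>0$, \eqref{eq:mf} gives
\[
\E\bigl[|K_v^W|e^{-h|K_v^W|}\bigr]\leq\E\min\{|K_v|,1/h\}\leq Ch^{-1/2}.
\]
A cluster $K$ offers at most $C|K|$ choices for the next edge, and each has a suitable label with conditional probability at most $C\eps$. The expected number of chains is therefore at most $e^{2ht}(C_1\eps h^{-1/2})^m$ for some constant $C_1$. With $h=(2C_1\eps)^2$ this equals $\exp(8C_1^2L^2)2^{-m}$, which is negligible for $m=\lceil L^3\rceil$. A union bound over $t$ and the starting vertex shows that the maximal number of ancestors of a cluster meeting $X_n$ is $\prec1$.

The line of descent to $x_s$ leaves each of its clusters from one of the first $s$ vertices of that cluster, counted from the entry point. So \eqref{eq:extent} gives $\langle x_s\rangle\prec s^{1/4}$ uniformly in $s\leq n$. A violation of the first claimed inequality requires $i\geq A$. Summing over dyadic $n\geq A$ therefore proves that inequality.

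\emph{The volume in a ball.} Suppose that $4\leq\beta\leq d$ and that $|X_n\cap\Lambda_R|\prec R^\beta$ uniformly over dyadic $R$. This holds for $\beta=d$, and only the values $R\leq n$ are at issue. By \eqref{eq:twopoint},
\[
T\one_{\Lambda_R}(z)\leq CR^d\max\{R,\langle z\rangle\}^{2-d}.
\]
By this bound and \eqref{eq:aiz}, we may apply \eqref{eq:peel2} with $f=\one_{\Lambda_R}$, $M=R^4$ and $a=1/2$. For any $\rho$ we have $\sum_{i\leq n}i^{-1/2}\one(x_i\in\Lambda_\rho)\leq2|X_n\cap\Lambda_\rho|^{1/2}$. Therefore
\[
|X_n\cap\Lambda_R|\prec R^4+\sum_{\rho\geq R\text{ dyadic}}R^d\rho^{2-d+\beta/2}\leq CR^{2+\beta/2}.
\]
The iterates of $\beta\mapsto2+\beta/2$ converge to $4$, so $|X_n\cap\Lambda_R|\prec R^4$.

It remains to rule out late returns. By \eqref{eq:alltimes}, the probability that $Z_n>p_c+n^{-1/3}$ is negligible. So \eqref{eq:pond} and \eqref{eq:mf} show that $I(o)\setminus X_n$ meets $\Lambda_R$ with probability at most $CR^dn^{-1/3}$. Taking $n$ to be an arbitrarily large fixed power of $R$, we deduce that $\P(|I(o)\cap\Lambda_R|>R^{4+\delta})$ decays faster than every power of $R$. A violation of the second claimed inequality requires $R\geq cA^{1/d}$, and summing over these integers $R$ completes the proof.
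\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are infinitely many trees by Theorem \ref{thm:general}, and \eqref{eq:main3} follows from Proposition \ref{prop:four}.

\emph{The upper bound \eqref{eq:main1}.} Fix a large integer $k$, and then $\delta>0$ with $(k+1)\delta<1$. Let $w_z(u)=\langle u-z\rangle^{-2+\delta}$. We apply Lemma \ref{lem:merge} with
\[
\eps_z(i,u)=Aw_z(u)\qquad\text{and}\qquad\mathcal J_z=\bigl\{X:|X\cap(z+\Lambda_R)|\leq AR^{4+\delta}\text{ for all }R\geq1\bigr\}.
\]
If $u_j=x_i$ then $|W_{j-1}|\geq i$. Apply \eqref{eq:alltimes} with $a$ close to $1/2$ and Proposition \ref{prop:four} with a smaller value of $\delta$, both with $A^{1/3}$ in place of $A$. Together they show that the probability that an invasion is not tame decays faster than every power of $A$.

We claim that $F_z$ satisfies a deterministic pointwise bound. For dyadic $R$ let $Q_R=\{u:R\leq\langle u-z\rangle<2R\}$. Say that $g\geq0$ has \emph{type} $(\gamma,\sigma)$ if, for every such $R$,
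\[
g(Q_R)\leq CR^{2+\gamma}\qquad\text{and}\qquad\max_{Q_R}g\leq CR^{2-d+\gamma+\sigma}.
\]
Suppose that this holds with $0\leq\gamma<1$ and $0\leq\sigma\leq d$. By \eqref{eq:twopoint}, the shells $Q_\rho$ with $\rho\leq R/4$ or $\rho\geq4R$ contribute at most $CR^{4-d+\gamma}$ to $Tg$ at each point of $Q_R$. The remaining shells contribute at most $CR^{4+\gamma}$ to $(Tg)(Q_R)$. Splitting at distance $\ell=R^{1-\sigma/d}$, their contribution at any one point of $Q_R$ is at most
\[
C\ell^2R^{2-d+\gamma+\sigma}+C\ell^{2-d}R^{2+\gamma}\leq CR^{4-d+\gamma+(1-2/d)\sigma}.
\]
It follows that $w_z\,Tg$ has type $(\gamma+\delta,(1-2/d)\sigma)$.

Let $X$ be the union of those $X_i$ that belong to $\mathcal J_z$. Then $A^{-1}w_z\one_X$ has type $(2\delta,d-4)$, and $\one_z$ has type $(0,0)$. Applying the preceding step at most $k-1$ times gives
\[
F_z(u)\leq CA^{k+1}\langle u-z\rangle^{2-d+\eta},\qquad\text{where }\eta=(k+1)\delta+(d-4)(1-2/d)^{k-1}.
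\]
We can make $\eta$ arbitrarily small by choosing first $k$ and then $\delta$. Recall that the convolution of $\langle\cdot\rangle^{\alpha-d}$ and $\langle\cdot\rangle^{\beta-d}$ is at most $C\langle\cdot\rangle^{\alpha+\beta-d}$ when $\alpha,\beta>0$ and $\alpha+\beta<d$. If $6+2\eta<d$, two applications of this bound give
\[
\langle F_x,TF_y\rangle\leq CA^{2k+2}\langle x-y\rangle^{6-d+2\eta}.
\]
Taking $A=\langle x-y\rangle^\delta$ in Lemma \ref{lem:merge} yields $\P(y\in\F_x)\leq C\langle x-y\rangle^{6-d+4\eta}$. This proves \eqref{eq:main1}, and summing over $y$ gives the upper bound in \eqref{eq:main2}.

\emph{The lower bound in \eqref{eq:main2}.} Fix a small $\delta>0$, and let $m=n^{1-3\delta}$ and $R=n^{1/4+\delta}$. By (E1) and \eqref{eq:mf},
\[
\E\sum_{j<n^{1/2+\delta}}\min\{|K_j|,m\}\leq Cn^{1-\delta/2}.
\]
On the other hand $\sum_{j<J_n}|K_j|\geq n$. So by \eqref{eq:count} and Markov's inequality, with probability tending to $1$ some cluster meeting $X_n$ has at least $m$ vertices. Proposition \ref{prop:four} then shows that, with probability tending to $1$, the tree $\F_o$ contains an open cluster of size at least $m$ that meets $\Lambda_R$. The same is true around every vertex. Hence, with probability tending to $1$, at least half of $\Lambda_R$ is covered by the trees that contain an open cluster of size at least $m$ meeting $\Lambda_{2R}$.

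By \eqref{eq:extent}, with probability tending to $1$ each such cluster has at least $m$ vertices in $\Lambda_{3R}$. Their number is then at most $m^{-1}|\{z\in\Lambda_{3R}:|K_z|\geq m\}|$, which has mean at most $CR^dm^{-3/2}$. Thus, with probability at least $1/2$, half of $\Lambda_R$ is covered by at most $CR^dm^{-3/2}$ trees. On this event, the Cauchy--Schwarz inequality shows that at least $cR^dm^{3/2}$ ordered pairs in $\Lambda_R$ lie in a common tree. By translation invariance,
\[
\E|\F_o\cap\Lambda_{2R}|\geq cm^{3/2}=cR^{6(1-3\delta)/(1+4\delta)}.
\]
Since $\delta$ was arbitrary, the proof is complete.
\end{proof}

\begin{question}
On a high-dimensional lattice, is $\P(y\in\F_x)$ comparable to $\dist(x,y)^{6-d}$? Is the minimal spanning forest of $\Z^d$ connected for $3\leq d\leq6$?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{Aiz} M. Aizenman. On the number of incipient spanning clusters. \emph{Nuclear Phys. B} 485, 1997.
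\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{Alex} K. S. Alexander. Percolation and minimal spanning forests in infinite graphs. \emph{Ann. Probab.} 23, 1995.
\bibitem{AM} K. S. Alexander and S. A. Molchanov. Percolation of level sets for two-dimensional random fields with lattice symmetry. \emph{J. Stat. Phys.} 77, 1994.
\bibitem{AGHS} O. Angel, J. Goodman, F. den Hollander, and G. Slade. Invasion percolation on regular trees. \emph{Ann. Probab.} 36, 2008.
\bibitem{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.
\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387, 2026.
\bibitem{CCN} J. T. Chayes, L. Chayes, and C. M. Newman. The stochastic geometry of invasion percolation. \emph{Comm. Math. Phys.} 101, 1985.
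\bibitem{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.
\bibitem{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{GHL} C. Gu, T. Hutchcroft, and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115, 2026.
\bibitem{Hara} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.
\bibitem{HHS} T. Hara, R. van der Hofstad, and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31, 2003.
\bibitem{H20} T. Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25, 2020.
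\bibitem{H22} T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} 189, 2022.
\bibitem{HMS} T. Hutchcroft, E. Michta, and G. Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51, 2023.
\bibitem{JR} T. S. Jackson and N. Read. Theory of minimum spanning trees. I. Mean-field theory and strongly disordered spin-glass model. \emph{Phys. Rev. E} 81, 2010.
\bibitem{KN09} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.
\bibitem{KN11} G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24, 2011.
\bibitem{LPS} R. Lyons, Y. Peres, and O. Schramm. Minimal spanning forests. \emph{Ann. Probab.} 34, 2006.
\bibitem{NP} A. Nachmias and Y. Peres. Critical random graphs: diameter and mixing time. \emph{Ann. Probab.} 36, 2008.
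\bibitem{NS94} C. M. Newman and D. L. Stein. Spin-glass model with dimension-dependent ground state multiplicity. \emph{Phys. Rev. Lett.} 72, 1994.
\bibitem{NS96} C. M. Newman and D. L. Stein. Ground-state structure in a highly disordered spin-glass model. \emph{J. Stat. Phys.} 82, 1996.
\bibitem{NTW} C. M. Newman, V. Tassion, and W. Wu. Critical percolation and the minimal spanning tree in slabs. \emph{Comm. Pure Appl. Math.} 70, 2017.
\bibitem{OAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{Sap} A. Sapozhnikov. Upper bound on the expected size of the intrinsic ball. \emph{Electron. Commun. Probab.} 15, 2010.
\end{thebibliography}

\end{document}
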